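\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bm}{\mathbf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{The entanglement spectrum of unique gapped ground states of quantum spin chains}
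\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a translation invariant finite range interaction on a spin chain with a unique gapped ground state. We show that the eigenvalues of the half-chain density matrix beyond the $D$ largest have total weight at most $C\exp(-c(\log D)^2/(\log\log D)^p)$. Up to the iterated logarithm, this is the decay conjectured by Okunishi, Hieida and Akutsu, and the exponent $2$ is optimal. When the interaction is frustration-free, we show that the ground state is exactly a matrix product state. Both results extend to inhomogeneous chains under a uniform version of uniqueness. An example shows that a gap alone cannot give an exponent larger than $3/2$.
\end{abstract}
\maketitle

\section{Introduction}

Matrix product states (MPS) were introduced in \cite{FNW}, and they form the variational class behind the density matrix renormalization group \cite{Wh}. How well they describe a ground state is decided by its entanglement spectrum, the list $\lambda_1\ge\lambda_2\ge\cdots$ of eigenvalues of the half-chain density matrix. Indeed, the error of an approximation with bond dimension $D$ is controlled by the tail $\eps(D)=\sum_{n>D}\lambda_n$ \cite{VC}.

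It is natural to ask how fast $\eps(D)$ decays in the presence of a gap. For integrable chains, corner transfer matrices give decay like $\exp(-c(\log D)^2)$ \cite{PKL}. Okunishi, Hieida and Akutsu conjectured that this law is universal for non-critical chains \cite{OHA}. The rigorous bounds have been weaker. Hastings' area law gives a power of $D$ \cite{Ha}. Arad, Kitaev, Landau and Vazirani obtained $\exp(-(\log D)^{4/3-o(1)})$ \cite{AKLV}, see also \cite{ALVV}. The approximate ground state projections recently constructed by Kuwahara \cite{Ku} raise $4/3$ to $3/2$. Thus, if the bond dimension needed for accuracy $\eps$ is written as $\exp((\log\frac1\eps)^{\vartheta+o(1)})$, the worst case of $\vartheta$ was known to lie between $1/2$ and $2/3$.

A related question is when the spectrum terminates. Every primitive MPS is a gapped ground state of a frustration-free interaction \cite{FNW}. Converse statements \cite{M1,O1} assume that the degeneracy of open chains is bounded. Similarly, the fermionic MPS representation of Bourne and Ogata \cite[Section 6]{BO} assumes that the reduced density matrices have bounded rank.

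Our starting point is the method by which the index of \cite{BO} is defined, which builds on \cite{M2,O2}. There, the split property provides a type I half-chain algebra on which the symmetry is implemented, and quasi-local automorphisms are cut in two at the cost of an inner automorphism. We implement the \emph{time evolution} on these algebras instead. The resulting half-chain Hamiltonians let us build a decoupled operator which is comparable to the full Hamiltonian. We use it to show that $\vartheta=1/2$ for unique gapped ground states. The same comparison removes the bounded rank assumption for frustration-free chains.

\subsection{Setting and outline}
We use the operator algebraic description of spin systems \cite{BR}. Fix $d\ge2$, let $\cA=\bigotimes_\Z \mathrm M_d$, and let $\cA_X$ be the subalgebra of $X\subset\Z$. An interaction is a family of self-adjoint $h_x\in\cA_{[x,x+1]}$ with $J=\sup_x\|h_x\|<\infty$. A bounded finite range interaction takes this form after grouping sites, which changes only the constants in our results. We denote the dynamics by $\tau$ and set $H_I=\sum_{x\in I}h_x$ for a finite interval $I$.

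Let $\omega$ be a $\tau$-ground state with GNS triple $(\cH,\pi,\Omega)$. We omit $\pi$ from the notation and subtract constants so that $\omega(h_x)=0$. The bulk Hamiltonian $H\ge0$ is defined by $e^{itH}A\Omega=\tau_t(A)\Omega$.

\begin{defn}\label{def}
We call $\omega$ \emph{gapped} if $H\ge\gamma(1-\proj\Omega)$ for some $\gamma>0$. We call $\omega$ \emph{isolated} if the following holds. Whenever $I_m$ are intervals with $|I_m|\to\infty$ and $\psi_m$ are states with $\sup_m\psi_m(H_{I_m})<\infty$, we have
\[
\lim_{m\to\infty}\frac1{|I_m|}\sum_{x\in I_m}\big\|(\psi_m-\omega)|_{\cA_{[x-r,x+r]}}\big\|=0\qquad\text{for every } r.
\]
\end{defn}

A gapped ground state is pure. By Lemma \ref{unique}, \emph{a unique gapped ground state of a translation invariant interaction is isolated}.

For a gapped $\omega$ and each bond $(x,x+1)$, we have $\cH=\cH_{\le x}\otimes\cH_{>x}$ (Lemma \ref{split}). We write $\lambda_n(x)$ for the decreasing eigenvalues of the reduced density matrix of $\Omega$, and $\eps_x(D)=\sum_{n>D}\lambda_n(x)$. Then $\eps_x(D)^{1/2}$ is the distance from $\Omega$ to the vectors of Schmidt rank at most $D$.

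The Schmidt rank of an operator across a bond is the least number of product operators that sum to it. Moving the bond by one site multiplies this rank by at most $d^2$. A bounded family $(A_i)$ with centers $x_i$ is \emph{almost local} if $\operatorname{dist}(A_i,\cA_{[x_i-r,x_i+r]})=O(r^{-\infty})$ uniformly in $i$. Constants $c,C>0$ may depend on the interaction and on $\omega$, but not on the bond or on any length scale.

The paper is organized as follows. Section \ref{half} constructs the half-chain Hamiltonians. Section \ref{number} shows that for an isolated gapped ground state the energy controls the number of excitations. In Section \ref{decay} we prove the main result, the bound on $\eps_x(D)$ stated in the abstract (Theorem \ref{main}). In Section \ref{mps} we prove that frustration-free isolated gapped ground states are MPS (Theorem \ref{ff}). Section \ref{opt} shows that the exponent $2$ is optimal, and that it can drop to $3/2$ if $\omega$ is not isolated (Theorem \ref{example}). Two standard estimates are collected in Appendix \ref{app}.

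\begin{rem}[A note on scope]
As in \cite{BO}, ``unique'' means that the infinite chain has only one $\tau$-ground state. The bounds of \cite{Ha,AKLV,Ku} need only a gap, and Theorem \ref{example} shows that some further hypothesis is needed for the exponent $2$. We do not remove the factor $(\log\log D)^p$, so the conjecture of \cite{OHA} is proved here at the level of the exponent. Our constants come from a compactness argument and are not explicit.
\end{rem}

\section{The half-chain Hamiltonians}\label{half}

\subsection{The split property}
We use the following theorem of De Roeck, Fraas and Carvalho. They obtain exponentially decaying interactions; the weaker form below suffices for us.

\begin{thm}[\cite{DFC}]\label{sre}
Let $\omega$ be a gapped ground state. There are a pure product state $\varphi$ and an automorphism $\alpha$ with $\omega\circ\alpha=\varphi$. Here $\alpha$ is the time-one evolution of a time-dependent interaction $\Psi$ such that, for some $\beta\in(0,1)$,
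\[
\sup_{t,x}\sum_{X\ni x}\|\Psi(X,t)\|\,e^{(\operatorname{diam}X)^\beta}<\infty .
\]
\end{thm}

It would do no harm to allow on-site ancillas in this statement, since they can be made part of the chain with an on-site gapped interaction. We fix $\omega,\varphi,\alpha$ until the end of Section \ref{mps}. The next lemma is a uniform version of Matsui's split property \cite{M2}.

\begin{lem}\label{split}
For every $x$ there is a factorization $\cH=\cH_{\le x}\otimes\cH_{>x}$ in which the two half-chain algebras act irreducibly on the two factors. Moreover, $\inf_x\lambda_1(x)>0$.
\end{lem}
\begin{proof}
By Lemma \ref{lr}(ii), $\alpha=\Ad(u_x)\circ(\alpha_L\otimes\alpha_R)$ with $(u_x)$ almost local. Hence $u_x^*\Omega$ represents the product of pure states $\varphi\circ(\alpha_L\otimes\alpha_R)^{-1}$, which gives the factorization. Approximating $u_x$ within $1/2$ by a local operator, we find $D_0$ independent of $x$ with $\eps_x(D_0)\le1/4$. Thus $\lambda_1(x)\ge3/(4D_0)$.
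\end{proof}

\begin{lem}\label{halfham}
Let $I=[a,a']$ and write $\cH=\cH_{\le a}\otimes(\C^d)^{\otimes(a'-a)}\otimes\cH_{>a'}$. There are self-adjoint operators $H_L$ on $\cH_{\le a}$ and $H_R$ on $\cH_{>a'}$, both bounded below, such that $H-H_I=H_L+H_R$.
\end{lem}
\begin{proof}
The group $e^{it(H-H_I)}$ implements the dynamics with the terms in $H_I$ removed. This dynamics fixes $\cA_{[a+1,a']}$ pointwise and preserves the two half-chain algebras. It therefore induces continuous automorphism groups of the type I factors $B(\cH_{\le a})$ and $B(\cH_{>a'})$. These are implemented by unitary groups $e^{itH_L}$ and $e^{itH_R}$ \cite[Example 3.2.35]{BR}.

By irreducibility, $H-H_I$ and $H_L+H_R$ differ by a scalar, which we absorb in $H_L$. The spectrum of $H_L+H_R$ contains the sum of the two spectra, so both operators are bounded below.
\end{proof}

\subsection{Unique ground states}
\begin{lem}\label{unique}
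Let the interaction be translation invariant, and suppose that the gapped ground state $\omega$ is its only translation invariant ground state. Then $\omega$ is isolated.
\end{lem}
\begin{proof}
Take $I_m,\psi_m$ as in Definition \ref{def}, and let $\sigma_x$ be the shift. Let $\mu$ be a limit point of the probability measures $|I_m|^{-1}\sum_{x\in I_m}\delta_{\psi_m\circ\sigma_x}$ on the compact state space. Its barycenter $\psi$ is translation invariant and satisfies $\psi(h_0)\le0=\omega(h_0)$.

The translation invariant ground states are exactly the minimizers of the mean energy \cite[Theorem 6.2.58]{BR}. Hence $\psi=\omega$. Because $\omega$ is pure, $\mu=\delta_\omega$. The claim follows since $\psi'\mapsto\|(\psi'-\omega)|_{\cA_{[-r,r]}}\|$ is weak$^*$ continuous.
\end{proof}

\section{The energy and the number of excitations}\label{number}

Let $p_x\in\cA_{\{x\}}$ be the rank one projection defined by $\varphi$. We set
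\[
\cB_X=\alpha(\cA_X),\qquad n_x=\alpha(1-p_x),\qquad N_X=\sum_{x\in X}n_x,\qquad N=N_\Z .
\]
The state $\omega$ is a pure product state over the algebras $\cB_{\{x\}}$. For a finite interval $I$, the space $\cK_I=\cB_I\Omega$ has dimension $d^{|I|}$ and is the joint kernel of the $n_x$ with $x\notin I$. By Lemma \ref{lr}(i), $\cD=\bigcup_I\cK_I$ is a core for $H$.

\begin{prop}\label{coercive}
\begin{enumerate}
\item[(i)] There is $C_0$ such that $\pm H_I\le C_0(N_I+1)$ for all finite intervals $I$.
\item[(ii)] If $\omega$ is isolated, then $N\le CH$ as quadratic forms.
\end{enumerate}
\end{prop}

We first rewrite $H$ as a sum of terms which annihilate $\Omega$, using the filter of \cite[Appendix D]{Ki}. We abbreviate $X(x,r)=[x-r,x+r]$.

\begin{lem}\label{terms}
There are self-adjoint $k_{x,r}\in\cB_{X(x,r)}$, $r\ge0$, with $\sup_x\|k_{x,r}\|=O(r^{-\infty})$ and the following properties, where $g_x=\sum_rk_{x,r}$.
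\begin{enumerate}
\item[(a)] $\pm k_{x,r}\le\|k_{x,r}\|N_{X(x,r)}$.
\item[(b)] $\sup_I\|H_I-\sum_{x\in I}g_x\|<\infty$.
\item[(c)] $\ip\xi{H\xi}=\sum_{x,r}\ip\xi{k_{x,r}\xi}$ for $\xi\in\cD$.
\end{enumerate}
If $h_x\Omega=0$ for all $x$, we may take $g_x=h_x$.
\end{lem}
\begin{proof}
Let $w$ be a real Schwartz function with $\int w=1$ and Fourier transform supported in $(-\gamma,\gamma)$. Set $g_x=\int w(t)\tau_t(h_x)\,dt$. Then $g_x\Omega=0$, and $(g_x)$ is almost local by the Lieb--Robinson bound. For $I=[a,a']$,
\[
\sum_{x\in I}g_x-H_I=i\int w(t)\int_0^t\tau_s\big([h_{a-1},h_a]+[h_{a'+1},h_{a'}]\big)\,ds\,dt .
\]
The right side is a sum of two almost local operators centered at $a$ and $a'$, which gives (b). Letting $I$ increase to $\Z$, we also get $HA\Omega=\sum_x[g_x,A]\Omega=\sum_xg_xA\Omega$ for almost local $A$. This gives (c) once the $k_{x,r}$ are defined.

Let $E_{x,r}:\cA\to\cB_{X(x,r)}$ be the partial expectation in the product state $\omega$, and put $E_{x,-1}=0$. Define $k_{x,r}=(E_{x,r}-E_{x,r-1})(g_x)$. These operators decay as claimed by Lemma \ref{lr}(i).

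The vector $E_{x,r}(g_x)\Omega$ is the projection of $g_x\Omega$ onto $\cK_{X(x,r)}$, so $k_{x,r}\Omega=0$. Therefore $k_{x,r}=qk_{x,r}q$ with $q=1-\prod_{y\in X(x,r)}(1-n_y)$. Since $q\le N_{X(x,r)}$, we obtain (a). If $h_x\Omega=0$, the same argument applies to $g_x=h_x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coercive}]
(i) Consider the $k_{x,r}$ with $x\in I$. Those with $X(x,r)\subset I$ are bounded by (a), and the others have bounded total norm. Now apply (b).

(ii) We average over intervals, in the manner of Knabe \cite{Kn}. Let $\psi$ be the state of a unit vector in $\cD$. For an interval $I$, let $\psi_I$ be the product of $\psi|_{\cB_I}$ and $\omega|_{\cB_{I^c}}$. It is given by a density matrix on $\cK_I$.

Fix $m$, and fix $k=k_{x,r}$ with support $X=X(x,r)$. Exactly $(m-2r)_+$ intervals of $m$ sites contain $X$, and for these $\psi_I(k)=\psi(k)$. For the other intervals, (a) gives $\psi_I(k)\le\|k\|\psi(N_{X\cap I})$, and each site of $X$ lies in at most $2r$ of them. Hence
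\[
\sum_{|I|=m}\psi_I(k)\le(m-2r)_+\psi(k)+2r\|k\|\psi(N_X)\le m\psi(k)+4r\|k\|\psi(N_X).
\]
Summing over $x$ and $r$, we find $C_1>0$ independent of $m$ such that
\begin{equation}\label{knabe}
\sum_{|I|=m}\psi_I(H)\le m\,\psi(H)+C_1\psi(N).
\end{equation}

We claim that for some $m$,
\begin{equation}\label{claim}
\ip\xi{H\xi}\ge\frac{2C_1}m\ip\xi{N\xi}\qquad\text{for all }\xi\in\cK_I\text{ and all } I \text{ with } |I|=m.
\end{equation}
Given the claim, the left side of \eqref{knabe} is at least $2C_1\psi(N)$. So $\psi(N)\le(m/C_1)\psi(H)$, which proves (ii).

Suppose that \eqref{claim} fails for every $m$, for an interval $I_m$ and a unit vector $\xi_m\in\cK_{I_m}$. As $H\Omega=N\Omega=0$, we may assume $\xi_m\perp\Omega$. The corresponding states $\psi_m$ satisfy
\[
\gamma\le\psi_m(H)<\frac{2C_1}m\psi_m(N_{I_m})\le2C_1 .
\]
In particular $\psi_m(N_{I_m})/m\ge\gamma/(2C_1)$.

A term $k_{x,r}$ with $x\notin I_m$ contributes to $\psi_m(H)$ only if $X(x,r)$ meets $I_m$, and such terms have bounded total norm. By (b) and (c), $\psi_m(H_{I_m})$ is therefore bounded above. Since $\omega$ is isolated, $(n_x)$ is almost local and $\omega(n_x)=0$, it follows that $\psi_m(N_{I_m})/m\to0$. This is a contradiction.
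\end{proof}

\section{The decay of the entanglement spectrum}\label{decay}

The aim of this section is the following theorem.

\begin{thm}\label{main}
Let $\omega$ be an isolated gapped ground state, for instance a unique gapped ground state of a translation invariant interaction. There are $c,C,p>0$ such that for all $x\in\Z$ and $D\ge3$,
\[
\eps_x(D)\le C\exp\Big(-c\,\frac{(\log D)^2}{(\log\log D)^p}\Big).
\]
\end{thm}

\begin{cor}
Given $n$ bonds and $\eps\in(0,1)$, put $L=3+\log(n/\eps)$. There is a vector within distance $\eps$ of $\Omega$ whose Schmidt rank across each of these bonds is at most $\exp(C\sqrt L(\log L)^{p/2})$.
\end{cor}
\begin{proof}
Following \cite{VC}, let $P_x$ project $\cH_{\le x}$ onto the first $D$ Schmidt vectors. For bonds $x_1<\dots<x_n$, the vector $P_{x_1}\cdots P_{x_n}\Omega$ has Schmidt rank at most $D$ across each $x_j$. Its distance from $\Omega$ is at most $\sum_j\eps_{x_j}(D)^{1/2}$.
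\end{proof}

The proof in \cite{AKLV} approximates $\proj\Omega$ by a polynomial in a truncated Hamiltonian. The norm of that Hamiltonian grows with the length of the window around the bond, and this slows the convergence. We use instead a polynomial in $M^{-1}H$, where $M$ is decoupled and comparable to $H$ up to a polylogarithmic factor.

Comparison with a product Hamiltonian is familiar from \cite{Ya}, and rank bounds through linear iterations appear in \cite{KU}. For locally gapped frustration-free chains, polynomial approximations of optimal degree were obtained by another method in \cite{AAG}.

\subsection{A decoupled comparison operator}
All constants are uniform in the bond, so we take $x=0$. Let $k$ be a large integer, and set
\[
\ell=\lceil\sqrt k\,\rceil,\qquad b=\lceil(3\log k)^{1/\beta}\rceil,\qquad I=[-10b,\,10b(\ell+1)],
\]
with $\beta$ as in Lemma \ref{lr}. Let $I^\circ$ be $I$ with $5b$ sites removed at each end. Let $U$ be the two-layer unitary that Lemma \ref{lr}(iii) gives for $I^\circ$ and $b$. It commutes with the operators $H_L,H_R$ of Lemma \ref{halfham}. For large $k$,
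\[
\widetilde N:=\sum_{x\in I^\circ}U(1-p_x)U^*\quad\text{satisfies}\quad\|\widetilde N-N_{I^\circ}\|\le C|I|^2k^{-3}\le1 .
\]
We define a bounded operator $W$ and a self-adjoint operator $M$ by
\[
W=C_0(\widetilde N+10b+2)+1-H_I,\qquad M=H+W .
\]
Proposition \ref{coercive}(i) gives $1\le W\le C(N_I+b)$. With part (ii), we obtain
\begin{equation}\label{compare}
W\ge1,\qquad H+1\le M\le C(H+b).
\end{equation}
On the other hand, Lemma \ref{halfham} shows that $M$ is decoupled:
\begin{equation}\label{decoupled}
U^*MU=H_L+H_R+C_0\sum_{x\in I^\circ}(1-p_x)+\text{const}.
\end{equation}
We set $G=(M^{-1}W)^kM^{-1}$.

\begin{lem}\label{approx}
We have $\ip\Omega{M\Omega}\le Cb$ and $\big\|\ip\Omega{M\Omega}\,G-\proj\Omega\big\|\le Cb\,e^{-ck/b}$.
\end{lem}
\begin{proof}
The first bound follows from \eqref{compare}. Put $T=M^{-1/2}WM^{-1/2}$. Then $0\le T\le1$ and $G=M^{-1/2}T^kM^{-1/2}$. Since $W\Omega=M\Omega$, the vector $\xi_0=M^{1/2}\Omega$ is fixed by $T$.

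Let $\xi\perp\xi_0$, and put $\eta=M^{-1/2}\xi$ and $\eta'=\eta-\ip\Omega\eta\Omega$. As $\eta'\perp\Omega$, the gap and \eqref{compare} give
\[
\ip\xi{(1-T)\xi}=\|H^{1/2}\eta'\|^2\ge\frac cb\|M^{1/2}\eta'\|^2=\frac cb\big\|\xi-\ip\Omega\eta\xi_0\big\|^2\ge\frac cb\|\xi\|^2 .
\]
Thus $T^k$ is within $e^{-ck/b}$ of $\proj{\xi_0}/\|\xi_0\|^2$. We multiply on both sides by the contraction $M^{-1/2}$ and use $\|\xi_0\|^2=\ip\Omega{M\Omega}$.
\end{proof}

\subsection{The Schmidt rank}
As in \cite{AKLV}, we cut each monomial of $G$ at the bond where it is cheapest to do so. The factors $M^{-1}$ do not commute with $W$, so we first resum them into resolvents.

\begin{lem}\label{rank}
For large $k$, there is an operator $G'$ with $\|G-G'\|\le e^{-k}$ whose Schmidt rank across $(0,1)$ is at most $\exp(Cb\sqrt k)$.
\end{lem}
\begin{proof}
Across any bond, $U$ has Schmidt rank at most $d^{Cb}$. We may therefore conjugate by $U$, and we now write $M,W$ for $U^*MU,U^*WU$. Then $W$ is a sum of terms, each supported on an interval of at most $10b$ sites. Their total norm is at most $C|I|\le k$.

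For $1\le j\le\ell$, call $(10bj,10bj+1)$ the $j$th bond. Each term crosses at most one of these bonds. Let $W_j$ be the sum of the terms crossing the $j$th bond, and let $W_0$ be the sum of the remaining terms. Across the $j$th bond, $W_j$ has Schmidt rank at most $d^{20b}$.

Put $\rho=1/(4k)$. For $z\in\C^{\ell+1}$ with all $|z_i|\le\rho$, we have $\|\sum_iz_iW_i\|\le1/4$. The Neumann series gives
\[
\Big(M-\sum_{i=0}^\ell z_iW_i\Big)^{-1}=\sum_{\bm}F_\bm z^\bm,\qquad G=\sum_{|\bm|=k}F_\bm .
\]
Fix $\bm$ with $|\bm|=k$, and choose $j\ge1$ with $m:=m_j\le k/\ell\le\ell$. Let $z'$ and $\bm'$ denote the remaining $\ell$ components, and set
\[
A(z')=M-\sum_{i\ne j}z_iW_i,\qquad f(z')=\big(A(z')^{-1}W_j\big)^mA(z')^{-1}.
\]
Then $F_\bm$ is the Taylor coefficient $f_{\bm'}$ of $f$, and $\|f\|\le e^{Ck\log k}$ on the polydisc of radius $\rho$. We make two approximations.

First, let $q=k^2$, and let each component of $z'$ range over $\rho/2$ times the $q$th roots of unity. The components of $\bm'$ are less than $q$, so
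\begin{equation}\label{grid}
q^{-\ell}\sum_{z'}f(z')\,(z')^{-\bm'}=\sum_{\mathbf n\ge0}f_{\bm'+q\mathbf n}(\rho/2)^{q|\mathbf n|}.
\end{equation}
By Cauchy's estimates, the terms with $\mathbf n\neq0$ have total norm at most
\[
e^{Ck\log k}\rho^{-k}\big((1-2^{-q})^{-\ell}-1\big)\le e^{C'k\log k}\,2^{-k^2}.
\]

Second, by Lemma \ref{expsum}, each $A(z')^{-1}$ is within $e^{-k^2}$ of a linear combination of at most $5k^4$ operators $e^{-tA(z')}$, $t>0$. We substitute these combinations on the left of \eqref{grid}. The resulting error is at most $e^{Ck\log k}e^{-k^2}$.

By \eqref{decoupled}, and because $W_j$ has been omitted, $A(z')$ is the sum of an operator to the left of the $j$th bond and an operator to its right. Each is a bounded perturbation of a self-adjoint operator that is bounded below. Hence $e^{-tA(z')}$ is a product operator across this bond.

We conclude that $F_\bm$ is within $e^{-k^2/2}$ of an operator whose Schmidt rank across the $j$th bond is at most
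\[
q^\ell\,(5k^4)^{m+1}\,d^{20bm}.
\]
Moving the bond to $(0,1)$ costs a factor of at most $d^{20b\ell}$. There are at most $(k+1)^{\ell+1}$ choices of $\bm$. As $m\le\ell$ and $\log k\le b$, the sum $G'$ of these approximations has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{split}, there is a unit product vector $\xi$ across $(0,1)$ with $\ip\Omega\xi=\lambda_1(0)^{1/2}\ge c$. By Lemmas \ref{approx} and \ref{rank}, a multiple of $G'\xi$ is within $Cb\,e^{-ck/b}$ of $\Omega$. Its Schmidt rank is at most $\exp(Cb\sqrt k)$.

For large $D$, take the largest $k$ for which this rank bound is at most $D$. Then $b\le C(\log\log D)^{1/\beta}$ and $k\ge c(\log D)^2/b^2$. This proves the theorem with $p=3/\beta$. Small $D$ are covered by increasing $C$.
\end{proof}

\section{Frustration-free interactions and matrix product states}\label{mps}

With our normalization $\omega(h_x)=0$, the ground state is frustration-free if $h_x\ge0$ for all $x$. We write $E^{(x)}_{\mu\nu}$ for the matrix units at the site $x$.

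\begin{thm}\label{ff}
Let $\omega$ be a frustration-free isolated gapped ground state.
\begin{enumerate}
\item[(i)] There is $D$ such that $\eps_x(D)=0$ for all $x$.
\item[(ii)] If $\omega$ is translation invariant, there are $m\le D$, a faithful density matrix $\varrho\in\mathrm M_m$ and matrices $v_1,\dots,v_d\in\mathrm M_m$ such that
\[
\omega\big(E^{(1)}_{\mu_1\nu_1}\cdots E^{(l)}_{\mu_l\nu_l}\big)=\Tr\big(\varrho\,v_{\mu_1}\cdots v_{\mu_l}v_{\nu_l}^*\cdots v_{\nu_1}^*\big)\qquad\text{for all } l.
\]
\end{enumerate}
\end{thm}
\begin{proof}
(i) We again take $x=0$. Since $h_y\Omega=0$ for all $y$, we use Lemma \ref{terms} with $g_y=h_y$. The operator of the closed form $\sum_yh_y$ agrees with $H$ on the core of local vectors, and so it equals $H$.

Let $\mathcal N=\bigcap_{y\ne0}\ker h_y$. Each $h_y$ with $y\ne0$ acts on one factor of $\cH_{\le0}\otimes\cH_{>0}$ and annihilates $\Omega$. Hence $\mathcal N$ contains every product of a left and a right Schmidt vector of $\Omega$. It suffices to bound $\dim\mathcal N$.

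Let $\psi$ be the state of a unit vector in $\mathcal N$. Then $\psi(H)\le J$, so $\psi(N)\le C$ by Proposition \ref{coercive}(ii). For $R\ge1$ put $\Lambda_R=[-R,R]$, and let $\psi^R$ be the product of $\omega|_{\cB_{\Lambda_R}}$ and $\psi|_{\cB_{\Lambda_R^c}}$. This is a normal state. We say that $(y,r)$ straddles $R$ if $X(y,r)$ meets both $\Lambda_R$ and its complement.

If $|y|\le R$, only straddling terms $k_{y,r}$ contribute to $\psi^R(h_y)$. If $|y|>R$, then $\psi(h_y)=0$, and only straddling terms contribute to $\psi^R(h_y)-\psi(h_y)$. By Lemma \ref{terms}(a),
\[
\psi^R(H)\le2\sum_{(y,r)\text{ straddling }R}\|k_{y,r}\|\,\psi(N_{X(y,r)}).
\]
A pair $(y,r)$ straddles at most $2r$ values of $R$. Therefore $\sum_R\psi^R(H)\le C\psi(N)\le C'$. Using Proposition \ref{coercive}(ii) once more, we get for every $R_0$
\[
R_0\,\psi(N_{\Lambda_{R_0}^c})\le\sum_{R=1}^{R_0}\psi^R(N)\le C''.
\]
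Choose $R_0>C''$. Then no unit vector in $\mathcal N$ is orthogonal to $\cK_{\Lambda_{R_0}}$, and so $\dim\mathcal N\le d^{2R_0+1}$.

(ii) We follow \cite{BJKW} and \cite[Sections 5 and 6]{BO}. The shift extends to a unital normal endomorphism of $B(\cH_{>0})$ whose range has commutant $\cA_{\{1\}}$. It therefore has the form $A\mapsto\sum_\mu S_\mu AS_\mu^*$, with isometries satisfying $S_\mu S_\nu^*=E^{(1)}_{\mu\nu}$. Consequently,
\[
E^{(1)}_{\mu_1\nu_1}\cdots E^{(l)}_{\mu_l\nu_l}=S_{\mu_1}\cdots S_{\mu_l}S_{\nu_l}^*\cdots S_{\nu_1}^* .
\]
Let $\varrho$ be the reduced density matrix on $\cH_{>0}$. Its support $P$ has finite rank by (i). Translation invariance gives $\varrho=\sum_\mu S_\mu^*\varrho S_\mu$, which implies $PS_\mu=PS_\mu P$. We take $v_\mu=PS_\mu P$.
\end{proof}

\section{The optimality of the exponent}\label{opt}

\subsection{Isolated ground states}
The transverse field Ising chain in its paramagnetic phase has a unique gapped ground state \cite{AM}. Its half-chain density matrix is proportional to $\bigotimes_{j\ge0}\operatorname{diag}(1,e^{-(2j+1)\kappa})$ for some $\kappa>0$ \cite{PKL}. The first $m$ factors give $2^m$ eigenvalues of size at least $ce^{-\kappa m^2}$. Hence $\eps_x(D)\ge\exp(-C(\log D)^2)$ for $D\ge 2$, and the exponent in Theorem \ref{main} cannot be improved.

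\subsection{Ground states which are not isolated}
\begin{thm}\label{example}
There is a finite range interaction, translation invariant except at the bond $(0,1)$, with a gapped ground state such that $\eps_0(D)\ge\exp(-C(\log D)^{3/2})$ for all $D\ge2$.
\end{thm}

Thus the exponent $3/2$ of \cite{Ku} is optimal when only a gap is assumed. In the example, a bubble of a competing phase costs bounded energy whatever its size. Entangled colored pairs, as in \cite{MS}, are created at the origin and diffuse inside the bubble. The exponent comes from the cost $n^3/t$ of transporting $n$ particles in time $t$, cf.\ \cite{DG}.

\begin{proof}
Each site has the basis $v,0,1,2$, which we call vacuum, hole and particles of two colors. A wall is a bond with exactly one $v$, and $\cW$ is the number of walls. Put $\theta=1/10$. The Hamiltonian $H'$ is the sum of $\cW$ and the following terms.
\begin{enumerate}
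\item[(a)] On each bond other than $(0,1)$, the term $\sum_{a=1,2}\proj{s_a}$ with $s_a=|a0\rangle-|0a\rangle$. On $(0,1)$, the term $\proj s$ with $s=|00\rangle-\Phi$ and $\Phi=(|11\rangle+|22\rangle)/\sqrt2$.
\item[(b)] At each site, $-\theta(|v\rangle\langle0|+|0\rangle\langle v|)$ times the projection onto configurations in which exactly one of the two neighbors is $v$.
\item[(c)] On $(0,1)$, the term $-\theta(|vv\rangle\langle00|+|00\rangle\langle vv|)$.
\end{enumerate}

\noindent{\bf The gap.} We work in the GNS space of the all-$v$ product vector $\delta$. The terms (b) sum to at least $-2\theta\cW$. So without (c), $H'$ is the bulk Hamiltonian of the ground state $\delta$, and (c) is a bounded perturbation. We have $H'\ge(1-2\theta)\cW-\theta$, which is at least $3/2$ on $\delta^\perp$, while $\ip\delta{H'\delta}=0$. Thus the spectrum below $3/2$ consists of one simple eigenvalue $E\in[-\theta,0]$. Its eigenvector $\Omega$ defines a gapped ground state, and $\ip\delta\Omega\ne0$.

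\smallskip\noindent{\bf The Schmidt spectrum.} Consider uncolored configurations $\eta$ with equal numbers $n(\eta)$ of particles on the two sides of $(0,1)$. To $\eta$ we associate the unit vector in which the $j$th particles to the left and to the right of this bond have the color state $\Phi$, for each $j$.

These vectors span an $H'$-invariant subspace which contains $\delta$, and hence $\Omega$. In this basis the off-diagonal entries of $H'$ are non-positive, so we may take $\Omega(\eta)\ge0$. In the sector with $n$ particles, the eigenvalues of the reduced density matrix occur in groups of $2^n$ equal values. Therefore
\begin{equation}\label{sector}
\eps_0(D)\ge\frac12\sum_{\eta:\,2^{n(\eta)}\ge2D}\Omega(\eta)^2 .
\end{equation}

\smallskip\noindent{\bf The amplitudes.} Let $\mathcal S$ be the set of these configurations whose non-vacuum sites are exactly $[-R+1,R]$. Let $\eta_0\in\mathcal S$ consist of holes only. It is reached from $\delta$ by $2R-1$ moves of type (b) or (c), through configurations with diagonal entry $3$. The eigenvalue equation gives $\Omega(\eta_0)\ge e^{-CR}$.

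The compression of $H'$ to $\mathcal S$ is $2-\mathcal L$. After exchanging particles and holes on the left, $\mathcal L$ is the generator of the symmetric simple exclusion process on $2R$ sites. In this picture, $\eta_0$ has its left half full, and $n(\eta)$ counts the particles in the right half.

The eigenvalue equation shows that $(2-E-\mathcal L)\Omega|_{\mathcal S}$ has non-negative entries. Hence $\Omega|_{\mathcal S}\ge e^{-t(2-E-\mathcal L)}\Omega|_{\mathcal S}$ entrywise for $t\ge0$. If $\mathbb P$ is the law of the process started at $\eta_0$, then
\begin{equation}\label{amp}
\sum_{\eta\in\mathcal S:\,n(\eta)\ge R/4}\Omega(\eta)\ge e^{-CR-3t}\,\mathbb P\big(n(\eta_t)\ge R/4\big).
\end{equation}

Take $t=R^{3/2}$ and $\zeta=R^{-1/2}$. Let $\mathbb P'$ be the law of the process with jump rates $e^{\zeta}$ to the right and $e^{-\zeta}$ to the left. For $|x|\le R$, let $Q_x$ be the number of particles to the right of $x$, and put $Z_x=e^{-\zeta(2Q_x+x)}$. This is G\"artner's transformation \cite{Ga}. Checking the four configurations of a bond shows that $u_x=\mathbb E'Z_x$ satisfies
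\[
\dot u_x=u_{x-1}+u_{x+1}-2\cosh(\zeta)\,u_x\quad(|x|<R),\qquad u_{\pm R}=e^{-\zeta R},\qquad u_x(0)\le1 .
\]
The maximum principle gives $u_0(t)\le e^{-\zeta R}+e^{-\zeta^2t}=2e^{-\sqrt R}$. By Markov's inequality, $\mathbb P'(n(\eta_t)\ge R/4)\ge1/2$ for large $R$.

Up to time $t$, the relative entropy of $\mathbb P'$ with respect to $\mathbb P$ is at most $C\zeta^2Rt=CR^{3/2}$. The entropy inequality now gives $\mathbb P(n(\eta_t)\ge R/4)\ge e^{-CR^{3/2}}$.

Finally, $|\mathcal S|\le4^R$. By \eqref{amp} and the Cauchy--Schwarz inequality, $\sum_{n(\eta)\ge R/4}\Omega(\eta)^2\ge e^{-CR^{3/2}}$. Taking $R=\lceil4\log_2(2D)\rceil$ in \eqref{sector} proves the claim for large $D$, and hence for all $D\ge2$ after increasing $C$.
\end{proof}

\appendix
\section{Locality estimates and exponential sums}\label{app}

The first lemma collects standard consequences of the Lieb--Robinson bound \cite{NSY}. Part (ii) is the factorization property used in \cite{O2} and \cite[Section 3]{BO}. Part (iii) goes back to \cite{Os}.

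\begin{lem}\label{lr}
Let $\alpha$ be as in Theorem \ref{sre}. After decreasing $\beta$, the following hold.
\begin{enumerate}
\item[(i)] $\alpha$ and $\alpha^{-1}$ map almost local families to almost local families with the same centers.
\item[(ii)] For each $x$, $\alpha=\Ad(u_x)\circ(\alpha_L\otimes\alpha_R)$. Here $\alpha_L,\alpha_R$ are automorphisms of the half-chains at the bond $(x,x+1)$, and $(u_x)$ is an almost local family of unitaries.
\item[(iii)] For each finite interval $I$ and $b\ge1$, there is a unitary $U$ supported within distance $4b$ of $I$ such that
\[
\|\alpha(A)-UAU^*\|\le C|I|e^{-b^\beta}\|A\|,\qquad A\in\cA_{\{x\}},\ x\in I .
\]
It is a product of two layers, each consisting of unitaries on disjoint intervals of at most $2b$ sites.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) is the usual quasi-locality estimate. For the others, remove from $\Psi$ the terms which cross a given set of bonds. The evolution $\alpha'_t$ of the remaining terms is a tensor product over the resulting intervals. The cocycle $\alpha_t\circ(\alpha'_t)^{-1}$ is generated by the removed terms, evolved by $\alpha'_t$. By the Lieb--Robinson bound, these are localized at the chosen bonds with stretched exponential tails.

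A single bond gives (ii). For (iii), take bonds at spacing $2b$ and truncate the generator at each bond to the surrounding $2b$ sites. Duhamel's formula bounds the error. We then keep only the unitaries in the light cone of $I$.
\end{proof}

The second lemma is the quadrature commonly used to invert sums of operators on different tensor factors, see \cite{Gr}.

\begin{lem}\label{expsum}
Let $A=M-B$ with $M\ge1$ self-adjoint and $\|B\|\le1/4$. For all $k$ above an absolute constant, $A^{-1}$ is within $e^{-k^2}$ of a linear combination of at most $5k^4$ operators $e^{-tA}$ with $t>0$.
\end{lem}
\begin{proof}
The semigroup $e^{-tA}$ is holomorphic in $\operatorname{Re}t>0$. For $|\arg t|\le\pi/4$ we have $\|e^{-tA}\|\le e^{-\operatorname{Re}t+|t|/4}\le e^{-|t|/3}$. Thus $A^{-1}=\int_{\mathbb R}g(s)\,ds$, where $g(s)=e^s\exp(-e^sA)$ is holomorphic on $|\operatorname{Im}s|\le\pi/4$ and
\[
\|g(s)\|\le e^{\operatorname{Re}s}\exp(-e^{\operatorname{Re}s}/3).
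\]
By Poisson summation and a shift of contour, the trapezoidal rule with step $k^{-2}$ has error $O(e^{-\pi^2k^2/2})$. Discarding the nodes with $|s|>2k^2$ adds an error $O(e^{-2k^2})$ and leaves $4k^4+1$ terms.
\end{proof}

\end{document}
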